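\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\numberwithin{equation}{section}

\begin{document}
\title[Rational and ruled surfaces]{Yamabe invariants of rational and ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A comparison with weighted projective spaces is used to show that the Yamabe invariant of $S^2\times S^2$ is strictly larger than that of $\CP^2$, which answers a question of LeBrun. It follows that $12\sqrt2\,\pi$ is the least positive Yamabe invariant of a K\"ahler surface. It is also shown that blowing up a rational surface can either raise or lower its Yamabe invariant, and the invariant is computed exactly for a new class of four-manifolds.
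\end{abstract}
\maketitle

\section{Introduction}

The subject of this article is the Yamabe invariant of four-manifolds which carry metrics of positive scalar curvature. The main examples are the rational and ruled complex surfaces.

\begin{definition}
The \emph{Yamabe constant} of a Riemannian four-manifold $(M,g)$, compact or not, is
\begin{align}\label{defY}
Y(M,[g])=\inf_u\frac{\int_M(6|\nabla u|^2+R_gu^2)\,dV_g}{\big(\int_Mu^4\,dV_g\big)^{1/2}},
\end{align}
where $u$ runs over the nonzero Lipschitz functions of compact support. If $M$ is closed, its \emph{Yamabe invariant} is $Y(M)=\sup_{[g]}Y(M,[g])$.
\end{definition}

Aubin \cite{Aubin} proved that $Y(M)\le Y(S^4)$, and LeBrun \cite{LeBrun97} proved that the invariant of $\CP^2$ is realized by the Fubini-Study metric. The two values are
\begin{align}
Y(S^4)=8\sqrt6\,\pi\approx 61.56,\qquad Y(\CP^2)=12\sqrt2\,\pi\approx53.31.
\end{align}
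If $M_1$ and $M_2$ have nonnegative Yamabe invariants, then by a theorem of Kobayashi \cite{Kobayashi},
\begin{align}\label{kob}
Y(M_1\#M_2)\ge\min\{Y(M_1),Y(M_2)\}.
\end{align}

\subsection{Ruled surfaces}
A rational surface is diffeomorphic either to $\CP^2\#k\CPb$ or to $S^2\times S^2$. In the first case, \eqref{kob} places its Yamabe invariant between those of $\CP^2$ and $S^4$. Whether this is also true of $S^2\times S^2$ is the open problem discussed by LeBrun in \cite{LeBrun23}. The product Einstein metric only has Yamabe constant $16\pi\approx50.27$. B\"ohm, Wang and Ziller \cite{BWZ} showed that $Y(S^2\times S^2)>16\pi$, by a perturbation argument which gives no explicit improvement.

The first result solves this problem. Throughout the paper, let
\begin{align}\label{Lambda}
\Lambda=\frac{96\sqrt{130}}{61}\,\pi\approx56.37,\qquad\text{so that}\qquad
\Lambda>8\sqrt5\,\pi>12\sqrt2\,\pi .
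\end{align}

\begin{theorem}\label{main}
If $M$ is an $S^2$-bundle over a closed surface, then $Y(M)\ge\Lambda$. In particular,
\begin{align}
Y(S^2\times S^2)>Y(\CP^2)\qquad\text{and}\qquad Y(\CP^2\#\CPb)>Y(\CP^2).
\end{align}
\end{theorem}

A compact K\"ahler surface has positive Yamabe invariant exactly when it is rational or ruled \cite{LeBrun99}. This leads to the following gap theorem, which is sharp because of $\CP^2$.

\begin{theorem}\label{gap}
If $M$ is a compact K\"ahler surface, then either $Y(M)\le0$ or $Y(M)\ge12\sqrt2\,\pi$. Moreover, any connected sum $M$ of copies of $S^2\times S^2$, $\CP^2$ and $\CPb$ satisfies $Y(M)\ge12\sqrt2\,\pi$, and satisfies $Y(M)\ge\Lambda$ if its signature is zero.
\end{theorem}

These results rest on an estimate for certain noncompact products. Let $S^2$ denote the unit sphere, and let $\HH^2_c$ be the complete simply connected surface of curvature $-c^2$, so that $\HH^2_0=\RR^2$.

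\begin{theorem}\label{model}
For $0\le c\le1$, the product metric $g_c$ on $S^2\times\HH^2_c$ satisfies
\begin{align}
Y(S^2\times\HH^2_c,[g_c])\ge\Lambda .
\end{align}
\end{theorem}

\begin{remark}
The relevance of $S^2\times\RR^2$ was recognized by Akutagawa, Florit and Petean \cite{AFP}. They proved that its Yamabe constant is a lower bound for $Y(S^2\times S^2)$, and found numerically that the infimum in \eqref{defY} over functions of the Euclidean variable alone is about $59.40$. That number is only an upper bound for the Yamabe constant. The best lower bounds in the literature appear to be $0.68\,Y(S^4)$ for $c=0$, due to Petean and Ruiz \cite{PeteanRuiz}, and $38.9\approx0.63\,Y(S^4)$ for all $c$, due to Ammann, Dahl and Humbert \cite{ADH3}. Both are smaller than $16\pi$. By comparison, $\Lambda>0.915\,Y(S^4)$.
\end{remark}

The comparison constant in the proof comes from work of Viaclovsky \cite{Viaclovsky} on the weighted projective spaces $\CP^2_{(n_0,n_1,n_2)}$. When each weight is less than the sum of the other two, the Bochner-K\"ahler metric of Bryant \cite{Bryant} is conformal to a self-dual Einstein metric. The latter is a Yamabe minimizer, and Viaclovsky used the orbifold Gauss-Bonnet and signature formulas to show that its Yamabe constant is
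\begin{align}\label{wps}
4\pi\sqrt6\,\Big(\frac2{n_0}+\frac2{n_1}+\frac2{n_2}-\frac{n_0^2+n_1^2+n_2^2}{n_0n_1n_2}\Big)^{1/2}.
\end{align}
Here these spaces serve as comparison models. If two weights agree, \eqref{wps} becomes the sharp constant in a weighted Sobolev inequality on hyperbolic three-space $\HH^3$. The quotient of $S^2\times\HH^2_c$ by rotations of the second factor is conformal, away from the axis, to $\HH^3$ minus a point. In this picture the two Yamabe functionals can be compared pointwise. The weights $(1,1,1)$ give the lower bound $12\sqrt2\,\pi$, the weights $(2,3,3)$ give $8\sqrt5\,\pi$, and the weights $(36,61,61)$ give $\Lambda$.

\subsection{Blow-ups and surgery}
For K\"ahler surfaces of nonnegative Kodaira dimension, LeBrun proved that the Yamabe invariant is unchanged by blowing up \cite{LeBrun99}. Gursky and LeBrun showed that this fails for the primary Hopf surfaces, which are not K\"ahler \cite{GurskyLeBrun}. By Theorem~\ref{main} it also fails for $\CP^2$, and in the opposite direction. The next result deals with further blow-ups.

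\begin{theorem}\label{upper}
If $k=2,3$ or $4$, then
\begin{align}
12\sq2\,\pi\le Y(\CP^2\#k\CPb)\le2\pi\sqrt{8k+58}.
\end{align}
\end{theorem}

For $k=2$ the upper bound is about $54.05$, which is within $1.4\%$ of the lower bound. The proof applies the $\mathrm{Spin}^c$ estimate of \cite{GurskyLeBrun}, which also underlies the upper bounds in \cite{Viaclovsky}, with an orientation that depends on the conformal class. The upper and lower estimates together give the following.

\begin{theorem}\label{compare}
Both $Y(S^2\times S^2)$ and $Y(\CP^2\#\CPb)$ are strictly larger than each of
\begin{align}
Y(\CP^2),\qquad Y(\CP^2\#\CP^2),\qquad Y(\CP^2\#2\CPb).
\end{align}
Thus the first blow-up of $\CP^2$ raises the Yamabe invariant, the second lowers it, and the inequality \eqref{kob} can be strict.
\end{theorem}

The products in Theorem \ref{model} are the model spaces for surgery on a circle in the theory of Ammann, Dahl and Humbert \cite{ADH1}. Since $\Lambda$ exceeds $Y(\CP^2)$, their theory now yields exact values.

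\begin{theorem}\label{surgery}
If $N$ is obtained from a closed four-manifold $M$ by surgery on a circle, then
\begin{align}\label{surg}
Y(N)\ge\min\{Y(M),\Lambda\}.
\end{align}
Furthermore, let $G$ be a group with a presentation having $i$ generators and $j$ relators, where $i-j=b_1(G)$. Then there is a closed oriented four-manifold with fundamental group $G$ and with Yamabe invariant equal to $12\sqrt2\,\pi$.
\end{theorem}

This applies to all finite cyclic groups, to the fundamental groups of all rational homology three-spheres, and to all classical knot groups. The case of free groups is due to Gursky and LeBrun \cite{GurskyLeBrun}. For recent exact computations in dimension three, see \cite{Loren,MWYZ}.

\begin{remark}
The exact value of $Y(S^2\times S^2)$ is not determined here, nor is the Yamabe constant of $S^2\times\RR^2$. The product of two round spheres with areas in the ratio $2:1$ has Yamabe energy $12\sqrt2\,\pi$, and the approach considered in \cite{LeBrun23} is to show that it is a Yamabe minimizer. The argument below does not decide that question.
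\end{remark}

\section{Weighted projective spaces}\label{secwps}

Fix a point $o\in\HH^3$, and let $\rho$ be the distance from $o$. For $0<p<2$, define
\begin{align}
V_p=1+\frac{p}{e^{2\rho}-1}=\Big(1-\frac p2\Big)+\frac p2\coth\rho .
\end{align}
The goal of this section is the following inequality.

\begin{proposition}\label{sobolev}
If $v$ is a Lipschitz function of compact support on $\HH^3$, then
\begin{align}\label{sob}
12\pi\int_{\HH^3}(|\nabla v|^2-v^2)\,dV\ge4\pi\sqrt{6(4-p)}\,\Big(2\pi\int_{\HH^3}V_p\,v^4\,dV\Big)^{1/2}.
\end{align}
\end{proposition}

\subsection{The hyperbolic ansatz}
This subsection explains the origin of \eqref{sob}, and is not needed for its proof. To a positive harmonic function $V$ on a domain in $\HH^3$, the ansatz of LeBrun \cite{LeBrun91} associates the self-dual metric $Vg_{\HH^3}+V^{-1}\theta^2$, where $\theta$ is a connection form with $d\theta=*dV$. The Yamabe problem for such metrics was studied in \cite{ViaclovskyFourier}. The scalar curvature is $-6/V$, so if the fibers have period $2\pi$, the Yamabe quotient of an invariant function $v$ is
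\begin{align}
\frac{12\pi\int(|\nabla v|^2-v^2)\,dV}{\big(2\pi\int V v^4\,dV\big)^{1/2}} .
\end{align}
For $p=a/b$, the choice $V=bV_p$ gives the conformal class of the Bochner-K\"ahler metric on $\CP^2_{(a,b,b)}$. For these weights \eqref{wps} equals $4\pi\sqrt{6(4-p)/b}$, which is the constant in \eqref{sob} once the factor $b$ is scaled out.

If $b>1$ this orbifold is singular along a two-sphere, so it is not covered by \cite{Viaclovsky}. Its Einstein metric is one of the edge-cone metrics of \cite{Abreu,AtiyahLeBrun}. For this reason a direct proof of \eqref{sob} will be given, using only the radial component of the Einstein equation.

\subsection{The Sobolev inequality}
The following lemma is the one-dimensional form of a theorem of Ilias \cite{Ilias}. The proof is Gromov's argument for the L\'evy-Gromov inequality \cite[Appendix C]{Gromov}.

\begin{lemma}\label{ilias}
Let $h$ be continuous on $[0,L]$, and smooth and positive on $(0,L)$, with $h''+h\le0$. Then every Lipschitz function $f$ on $[0,L]$ satisfies
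\begin{align}
\int_0^L\Big(\frac12(f')^2+f^2\Big)h^3\,ds\ge\Big(\int_0^Lh^3\,ds\Big)^{1/2}\Big(\int_0^Lf^4h^3\,ds\Big)^{1/2}.
\end{align}
\end{lemma}

\begin{proof}
Normalize so that $\int_0^Lh^3\,ds=1$. Let $S(\alpha)=\frac34\int_0^\alpha\sin^3z\,dz$, and define $\sigma:[0,L]\to[0,\pi]$ by $S(\sigma(s))=\int_0^sh^3$. The claim is that $\sigma'\ge1$, or equivalently that $h^3\ge S'(\sigma)$.

Fix $s_0\in(0,L)$, and write $\sigma_0=\sigma(s_0)$. Choose $b>0$ and $\alpha\in(0,\pi)$ so that $h_0(s)=b\sin(s-s_0+\alpha)$ has the same value and derivative as $h$ at $s_0$. The Wronskian $h'h_0-hh_0'$ vanishes at $s_0$, and is nonincreasing as long as $h_0>0$. It follows that $0<h\le h_0$ on all of $(0,L)$. Integrating on either side of $s_0$ gives
\begin{align}\label{twosides}
\frac{S(\sigma_0)}{h^3(s_0)}\le\frac{S(\alpha)}{S'(\alpha)},\qquad
\frac{1-S(\sigma_0)}{h^3(s_0)}\le\frac{1-S(\alpha)}{S'(\alpha)} .
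\end{align}
The function
\begin{align}
\frac{S(\alpha)}{S'(\alpha)}=\int_0^\alpha(\cos z-\cot\alpha\,\sin z)^3\,dz
\end{align}
is increasing, and by symmetry $(1-S)/S'$ is decreasing. Therefore $h^3(s_0)\ge S'(\sigma_0)$ follows from the first inequality in \eqref{twosides} if $\alpha\le\sigma_0$, and from the second if $\alpha\ge\sigma_0$. This proves the claim.

Regard $F=f\circ\sigma^{-1}$ as a function on the unit sphere $S^4$, depending on the distance from a pole. Let $\nu$ be the uniform probability measure on $S^4$. Then $F$ has the same distribution under $\nu$ as $f$ has under $h^3ds$, and $|F'(\sigma(s))|\le|f'(s)|$ by the claim. The lemma now follows from the sharp Sobolev inequality
\begin{align}
\int_{S^4}\Big(\frac12|\nabla F|^2+F^2\Big)d\nu\ge\Big(\int_{S^4}F^4\,d\nu\Big)^{1/2},
\end{align}
which says that the round metric is a Yamabe minimizer \cite{Aubin}.
\end{proof}

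\begin{proof}[Proof of Proposition \ref{sobolev}]
Replace $v$ by the symmetric decreasing rearrangement of $|v|$ about $o$. This is again Lipschitz with compact support, it has the same $L^2$ norm, and its Dirichlet integral is no larger (see \cite{Baernstein}). Since $V_p$ is a decreasing function of $\rho$, the Hardy-Littlewood inequality shows that $\int V_pv^4\,dV$ does not decrease. So one may assume that $v=v(\rho)$. With $w=v\sinh\rho$, an integration by parts gives
\begin{align}
\int_{\HH^3}(|\nabla v|^2-v^2)\,dV=4\pi\int_0^\infty w_\rho^2\,d\rho,
\end{align}
and \eqref{sob} becomes
\begin{align}\label{oned}
\int_0^\infty w_\rho^2\,d\rho\ge\sqrt{\frac{4-p}{3}}\,\Big(\int_0^\infty\frac{V_p\,w^4}{\sinh^2\rho}\,d\rho\Big)^{1/2}.
\end{align}

Introduce a new variable $x\in[0,1)$ by
\begin{align}
\frac1x=\frac p2+\Big(1-\frac p2\Big)\coth\rho .
\end{align}
Let $\kappa=(1-p/2)^{-1}$, and define
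\begin{align}
\ell=\frac p2+(1-p)x,\qquad m=x\ell,\qquad\varphi=\frac{x(1-x)\big(1+(1-p)x\big)}{\ell},
\end{align}
noting that $\ell>0$ on $[0,1]$. Differentiation gives
\begin{align}
x_\rho=\frac{x^2}{\kappa\sinh^2\rho}=\kappa(1-x)\big(1+(1-p)x\big),\qquad x_{\rho\rho}=-2\kappa\ell\,x_\rho,
\end{align}
and also $V_p=\kappa m/x^2$.

Write $w=xf$. Since $\sinh\rho/x$ is smooth and $x_\rho>0$ on $[0,\infty)$, the function $f$ is Lipschitz in $x$, and it vanishes near $x=1$. Using the identity
\begin{align}
w_\rho^2=x^2f_\rho^2-xx_{\rho\rho}f^2+(xx_\rho f^2)_\rho,
\end{align}
one finds
\begin{align}\label{inx}
\begin{split}
\int_0^\infty w_\rho^2\,d\rho&=2\kappa\int_0^1\Big(\frac12\varphi f_x^2+f^2\Big)m\,dx,\\
\int_0^\infty\frac{V_p\,w^4}{\sinh^2\rho}\,d\rho&=\kappa^2\int_0^1f^4\,m\,dx .
\end{split}
\end{align}

Define $s$ by $ds=\varphi^{-1/2}dx$. As $\varphi$ has simple zeros at $0$ and $1$, the variable $s$ ranges over a finite interval $[0,L]$, and $f$ is Lipschitz in $s$. Put
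\begin{align}
A=\sqrt m,\qquad C=\sqrt\varphi,\qquad h=(A^2C)^{1/3},
\end{align}
so that $m\,dx=h^3ds$ and $\varphi f_x^2=f_s^2$. (Up to constant factors, $A$ and $C$ are the radii of the Berger spheres in the Einstein metric.) A direct computation shows that
\begin{align}
\begin{split}
\frac{A_{ss}}{A}&=\frac{\varphi_xm_x}{4m}-\frac{p^2\varphi}{16m^2}=-1+\frac{p(2-p)^2}{16\,\ell^3},\\
\frac{C_{ss}}{C}&=\frac{\varphi_{xx}}2=-1-\frac{p(2-p)^2}{8\,\ell^3}.
\end{split}
\end{align}
Consequently,
\begin{align}
\frac{h_{ss}}h=\frac13\Big(\frac{2A_{ss}}A+\frac{C_{ss}}C\Big)-\frac29\Big(\frac{A_s}A-\frac{C_s}C\Big)^2\le-1,
\end{align}
and Lemma \ref{ilias} applies. Since
\begin{align}
\int_0^Lh^3\,ds=\int_0^1m\,dx=\frac{4-p}{12},
\end{align}
the inequality \eqref{oned} follows from \eqref{inx}.
\end{proof}

\section{Lower estimates}\label{seclower}

Two elementary inequalities are needed for the comparison.

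\begin{lemma}\label{elem}
The function
\begin{align}
\Phi(z)=\frac{z^2}{\sinh^2z}+\frac{z^2}3,\qquad\Phi(0)=1,
\end{align}
is nondecreasing on $[0,\infty)$. Also, for all $r>0$,
\begin{align}\label{cusa}
\frac{\sinh r}{r}\le\frac{43}{60}+\frac3{10}\cosh r .
\end{align}
\end{lemma}

\begin{proof}
The derivative of $\Phi$ is
\begin{align}
\Phi'(z)=\frac{2z}{\sinh^3z}\Big(\frac13\sinh^3z-z\cosh z+\sinh z\Big).
\end{align}
The expression in parentheses vanishes at $z=0$, and its derivative is $\sinh z\,(\sinh z\cosh z-z)\ge0$. This proves the first statement. For the second, the right-hand side of \eqref{cusa} minus the left-hand side equals
\begin{align}
\frac{(r^2-2)^2}{240}+\sum_{j\ge3}\Big(\frac3{10}-\frac1{2j+1}\Big)\frac{r^{2j}}{(2j)!},
\end{align}
in which every term is nonnegative.
\end{proof}

The passage to hyperbolic space in the next proof is of the type used by Beckner for the Grushin operator \cite{Beckner}.

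\begin{proof}[Proof of Theorem \ref{model}]
In polar coordinates on the second factor,
\begin{align}
g_c=g_{S^2}+dr^2+J^2d\vartheta^2,\qquad J=\frac{\sinh cr}{c},
\end{align}
with $J=r$ when $c=0$. The scalar curvature is $R=2(1-c^2)$.

Let $u\ge0$ be Lipschitz with compact support. For each $y\in S^2$, replace $u(y,\cdot)$ by its symmetric decreasing rearrangement on $\HH^2_c$. This preserves the $L^2$ and $L^4$ norms and the Lipschitz condition, and does not increase the Dirichlet integral in the $\HH^2_c$ directions \cite{Baernstein}. Rearrangement is also a contraction in $L^2(\HH^2_c)$. Applying this to difference quotients along the three rotation fields of $S^2$ shows that the Dirichlet integral in the $S^2$ directions does not increase either. So it suffices to consider functions $u=u(y,r)$. The set $\{r=0\}$ has codimension two, so a logarithmic cutoff approximates such a function, in both $W^{1,2}$ and $L^4$, by functions which vanish for small $r$. One may therefore assume that $u$ has compact support in the half-cylinder
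\begin{align}
Z=S^2\times(0,\infty),\qquad g_Z=g_{S^2}+dr^2 .
\end{align}

Let $w=J^{1/2}u$. Integration by parts in $r$ gives
\begin{align}\label{liouville}
\begin{split}
\int(6|\nabla u|^2+Ru^2)\,dV_{g_c}&=12\pi\int_Z(|\nabla w|^2+q_cw^2)\,dV_Z,\\
\int u^4\,dV_{g_c}&=2\pi\int_Z\frac{w^4}J\,dV_Z,
\end{split}
\end{align}
where
\begin{align}
q_c=\frac R6+\frac{(J^{1/2})_{rr}}{J^{1/2}}=\frac{1-c^2}3+\frac{c^2}4-\frac1{4J^2}=\frac13-\frac{\Phi(cr)}{4r^2}.
\end{align}
Since $c\le1$, Lemma \ref{elem} implies that
\begin{align}\label{qc}
q_c\ge q_1=\frac14-\frac1{4\sinh^2r}.
\end{align}

Next, define $\rho\in(0,\infty)$ by $\sinh\rho\,\sinh r=1$. Then $d\rho=-dr/\sinh r$ and $\coth\rho=\cosh r$, and
\begin{align}
\frac{g_Z}{\sinh^2r}=d\rho^2+\sinh^2\!\rho\;g_{S^2}
\end{align}
is the hyperbolic metric on $\HH^3\setminus\{o\}$. The point $o$ corresponds to $r=\infty$, and the sphere at infinity corresponds to $r=0$. The function $v=(\sinh r)^{1/2}w$ is Lipschitz with compact support in $\HH^3\setminus\{o\}$. The conformal invariance of the operator $-\Delta+R/8$ in dimension three gives
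\begin{align}
\int_Z\Big(|\nabla w|^2+\frac14w^2\Big)dV_Z=\int_{\HH^3}\Big(|\nabla v|^2-\frac34v^2\Big)dV .
\end{align}
Since $dV_Z=\sinh^3r\,dV$, one also has $\int_Z w^2\sinh^{-2}r\,dV_Z=\int_{\HH^3}v^2\,dV$. Together with \eqref{liouville} and \eqref{qc}, this yields
\begin{align}\label{numer}
\int(6|\nabla u|^2+Ru^2)\,dV_{g_c}\ge12\pi\int_{\HH^3}(|\nabla v|^2-v^2)\,dV .
\end{align}

Finally, take $p=36/61$. Since $J\ge r$ and $\cosh r=\coth\rho$, the inequality \eqref{cusa} shows that
\begin{align}
\frac{\sinh r}J\le\frac{43}{60}+\frac3{10}\coth\rho=\frac{61}{60}\,V_p .
\end{align}
Hence
\begin{align}\label{denom}
\int u^4\,dV_{g_c}=2\pi\int_{\HH^3}\frac{\sinh r}{J}\,v^4\,dV\le\frac{61}{60}\cdot2\pi\int_{\HH^3}V_p\,v^4\,dV .
\end{align}
By \eqref{numer}, \eqref{denom} and Proposition \ref{sobolev},
\begin{align}
Y(S^2\times\HH^2_c,[g_c])\ge4\pi\Big(6\cdot\frac{208}{61}\cdot\frac{60}{61}\Big)^{1/2}=\Lambda ,
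\end{align}
as required.
\end{proof}

For products, the next proposition is due to Akutagawa, Florit and Petean \cite{AFP}. The same localization works for bundles.

\begin{proposition}\label{adiabatic}
If $M$ is an $S^2$-bundle over a closed surface $\Sigma$, then $Y(M)\ge Y(S^2\times\RR^2,[g_0])$.
\end{proposition}

\begin{proof}
Write $Y_0=Y(S^2\times\RR^2,[g_0])$. The structure group of the bundle reduces to $\mathrm O(3)$. Choose an $\mathrm O(3)$-connection and a metric $g_\Sigma$ on the base. Let $\hat g_t$ be the associated submersion metric, with unit round fibers and base metric $t^2g_\Sigma$. By O'Neill's formulas, $R_{\hat g_t}=2+O(t^{-2})$ as $t\to\infty$.

Fix $\epsilon>0$. Cover $\Sigma$ by the interiors of finitely many closed coordinate discs $U_i$, over each of which the bundle is trivial and $g_\Sigma$ is within a factor $1+\epsilon$ of the Euclidean metric. After the coordinates are multiplied by $t$, the coefficients of the connection form are $O(t^{-1})$. So for large $t$, the metric $\hat g_t$ over $U_i$ is within a factor $1+2\epsilon$ of $g_0$.

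Choose smooth functions $\chi_i$ on $\Sigma$, supported in the interior of $U_i$, with $\sum\chi_i^2=1$. Then $|\nabla\chi_i|=O(t^{-1})$. For any Lipschitz function $u$ on $M$, with all norms taken with respect to $\hat g_t$,
\begin{align}
\begin{split}
\frac{Y_0}{(1+2\epsilon)^4}\|u\|_{L^4}^2&\le\frac{Y_0}{(1+2\epsilon)^4}\sum_i\|\chi_iu\|_{L^4}^2\\
&\le\sum_i\int_M\big(6|\nabla(\chi_iu)|^2+2\chi_i^2u^2\big)\,dV\\
&=\int_M\Big(6|\nabla u|^2+\Big(2+6\sum_i|\nabla\chi_i|^2\Big)u^2\Big)dV\\
&\le\big(1+O(t^{-2})\big)\int_M(6|\nabla u|^2+R_{\hat g_t}u^2)\,dV .
\end{split}
\end{align}
The result follows upon letting $t\to\infty$, and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorem \ref{model} with Proposition \ref{adiabatic}, and recall that $\CP^2\#\CPb$ is the nontrivial $S^2$-bundle over $S^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
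By \cite{LeBrun99}, a compact K\"ahler surface with $Y(M)>0$ has Kodaira dimension $-\infty$. By the classification of surfaces, it is then diffeomorphic to $\CP^2$ or to $P\#k\CPb$, where $P$ is an $S^2$-bundle over a closed surface. The first statement follows from Theorem \ref{main} and \eqref{kob}, and so does the bound $12\sqrt2\,\pi$ for connected sums. If the signature of the connected sum is zero, the summands $\CP^2$ and $\CPb$ can be grouped in pairs. Then $M$ is a connected sum of $S^2$-bundles, and $Y(M)\ge\Lambda$.
\end{proof}

\section{Upper estimates}\label{secupper}

Let $(M,g)$ be a closed oriented Riemannian four-manifold, with signature $\tau(M)$. For $\xi\in H^2(M;\RR)$, write $\xi=\xi^++\xi^-$ for the decomposition into the classes of self-dual and anti-self-dual harmonic forms. The following estimate is due to Gursky and LeBrun \cite{GurskyLeBrun}. The short proof recalled here follows \cite{Viaclovsky}.

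\begin{proposition}\label{GL}
Let $\xi$ be the first Chern class of a $\mathrm{Spin}^c$ structure on $M$. Then
\begin{align}
Y(M,[g])&\le4\sqrt2\,\pi\sqrt{(\xi^+)^2}&&\text{if }\ \xi^2>\tau(M),\label{GLplus}\\
Y(M,[g])&\le4\sqrt2\,\pi\sqrt{(\xi^+)^2-\xi^2}&&\text{if }\ \xi^2<\tau(M).\label{GLminus}
\end{align}
\end{proposition}

\begin{proof}
Since $(\xi^+)^2-\xi^2=-(\xi^-)^2$, the second estimate is the first one for the opposite orientation. So assume that $\xi^2>\tau(M)$. Give the determinant line bundle a connection with harmonic curvature $F$, so that $\int_M|F^+|^2dV=4\pi^2(\xi^+)^2$. The Dirac operator has index $(\xi^2-\tau(M))/8>0$, and hence there is a nonzero harmonic spinor $\psi$ of positive chirality. The Lichnerowicz formula and the refined Kato inequality give
\begin{align}
\frac12\Delta|\psi|^2\ge\frac43\big|\nabla|\psi|\big|^2+\frac14\big(R-2\sqrt2\,|F^+|\big)|\psi|^2 .
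\end{align}
It follows that the smooth function $u=(|\psi|^2+\epsilon)^{1/3}$ satisfies
\begin{align}
6\Delta u\ge\big(R-2\sqrt2\,|F^+|\big)\frac{|\psi|^2}{|\psi|^2+\epsilon}\,u .
\end{align}
Multiply by $u$ and integrate. By the Cauchy-Schwarz inequality,
\begin{align}
\int_M(6|\nabla u|^2+Ru^2)\,dV\le2\sqrt2\,\|F^+\|_{L^2}\|u\|_{L^4}^2+O(\epsilon^{2/3}),
\end{align}
and \eqref{GLplus} follows upon letting $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
The lower bound follows from \eqref{kob}. For the upper bound, let $g$ be any metric on $M=\CP^2\#k\CPb$, and let $\omega$ be the class of a nonzero self-dual harmonic form. Since $b^+=1$, one has $(\xi^+)^2=(\xi\cdot\omega)^2/\omega^2$ for every class $\xi$.

Consider the bases $H,E_1,\dots,E_k$ of $H^2(M;\mathbb Z)$ in which the intersection form is $\mathrm{diag}(1,-1,\dots,-1)$ and $H\cdot\omega>0$. In any such basis, a class with all coefficients odd is the first Chern class of a $\mathrm{Spin}^c$ structure. Only finitely many integral classes $H$ have $H^2=1$ and $|H\cdot\omega|$ below a given bound, so the basis can be chosen to minimize $a_0=H\cdot\omega$. Put $a_i=E_i\cdot\omega$. After changing signs and reordering, one may assume that $a_1\ge\dots\ge a_k\ge0$. Since $\omega^2>0$, one has $a_0>a_1$, and $\omega$ can be scaled so that
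\begin{align}
a_0-a_1=1 .
\end{align}

Reflection in an integral class of square $-1$ or $-2$ preserves the lattice and each component of the positive cone. Reflection in $H-E_1-E_2$ replaces $a_0$ by $a_0+2(1-a_2)$. If $k\ge3$, reflection in $H-E_1-E_2-E_3$ replaces $a_0$ by $a_0+(1-a_2-a_3)$. The minimality of $a_0$ therefore implies that $a_2\le1$, and that $a_2+a_3\le1$ when $k\ge3$. As $k\le4$, it follows that $\sum_{i\ge2}a_i\le2$, and so $\sum_{i\ge2}a_i^2\le2a_1$. Consequently,
\begin{align}
\omega^2=2a_1+1-\sum_{i\ge2}a_i^2\ge1 .
\end{align}

First, suppose that $\omega^2\le4$. The class $\xi=3H-E_1-\dots-E_k$ has $\xi^2=9-k>\tau(M)$, and
\begin{align}
0<\xi\cdot\omega=2a_1+3-\sum_{i\ge2}a_i\le\omega^2+2 .
\end{align}
Since $1\le\omega^2\le4$, this gives $(\xi^+)^2\le(\omega^2+2)^2/\omega^2\le9$. By \eqref{GLplus}, $Y(M,[g])\le12\sqrt2\,\pi$, which is less than the asserted bound.

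Next, suppose that $\omega^2\ge4$. Let
\begin{align}
\xi=n(H-E_1)-3E_2-\sum_{i\ge3}E_i,
\end{align}
where $n$ is an odd integer. Since $(H-E_1)\cdot\omega=1$, one can choose $n$ so that $|\xi\cdot\omega|\le1$, and then $(\xi^+)^2\le1/4$. For every $n$, one has $\xi^2=-(k+7)<\tau(M)$. By \eqref{GLminus},
\begin{align}
Y(M,[g])\le4\sqrt2\,\pi\sqrt{k+7+\tfrac14}=2\pi\sqrt{8k+58},
\end{align}
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
As in \cite{GurskyLeBrun}, applying \eqref{GLplus} to the class $(3,1)$ gives $Y(\CP^2\#\CP^2)\le8\sqrt5\,\pi$. Theorem \ref{upper} gives
\begin{align}
Y(\CP^2\#2\CPb)\le2\sqrt{74}\,\pi<8\sqrt5\,\pi .
\end{align}
The result now follows from Theorem \ref{main} and \eqref{Lambda}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surgery}]
Ammann, Dahl and Humbert \cite{ADH1} proved that there is a constant $\Lambda_{4,1}>0$ such that $Y(N)\ge\min\{Y(M),\Lambda_{4,1}\}$ whenever $N$ is obtained from a closed four-manifold $M$ by surgery on a circle. By their square-integrability theorem \cite{ADH2} (see also \cite{ADH3}), this constant satisfies
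\begin{align}
\Lambda_{4,1}\ge\inf_{0\le c\le1}Y(S^2\times\HH^2_c,[g_c]).
\end{align}
So \eqref{surg} follows from Theorem \ref{model}.

For the second statement, let $X$ be obtained from the connected sum of $i$ copies of $S^1\times S^3$ by surgery on $j$ disjoint circles which represent the relators. Then $X$ is orientable, $\pi_1(X)=G$, and $\chi(X)=2-2i+2j$. Hence
\begin{align}
b_2(X)=\chi(X)-2+2b_1(G)=0 .
\end{align}
Since $Y(S^1\times S^3)=Y(S^4)$ by \cite{Kobayashi,Schoen}, the inequalities \eqref{kob} and \eqref{surg} give $Y(X)\ge\Lambda$. A further application of \eqref{kob} shows that $Y(\CP^2\#X)\ge12\sqrt2\,\pi$.

Conversely, the canonical $\mathrm{Spin}^c$ structure on $\CP^2$ and any $\mathrm{Spin}^c$ structure on $X$ determine one on $\CP^2\#X$, with $\xi^2=9>1=\tau(\CP^2\#X)$. As $b^-=0$, every metric has $\xi^+=\xi$, and \eqref{GLplus} gives $Y(\CP^2\#X)\le12\sqrt2\,\pi$. Thus $\CP^2\#X$ has the required properties.
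\end{proof}

\end{document}
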